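# Half-space discrepancy has order $(\log N)^d$ on average over directions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Project $N$ points of the cube $[0,1]^d$ onto a line, take the $L^q$ norm of the resulting discrepancy function, and average over all directions. We prove that the least possible value has order $(\log N)^d$ for every $d\ge2$ and every $1<q\le\infty$. For $q=1$ we obtain the lower bound $(\log N)^{d-1}$, within one logarithm of the upper bounds of Beck–Chen and Chen–Travaglini. The proof rests on the relation between shearlets and the wavelet transform of the affine Radon transform.

*Keywords:* discrepancy; half-spaces; Radon transform; shearlets.

## 1. Introduction

A finite set can imitate Lebesgue measure very well on axis-parallel boxes, and much less well on half-spaces. For $N$ points in a cube of $\mathbb R^d$, the error in the worst half-space is at least of order $N^{1/2-1/(2d)}$. This comes from the work of Beck [3] and Alexander [1] on a question of Roth, and Matoušek [11] showed that the order is attained.

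The large errors can, however, be confined to very few directions. Beck and Chen [4] constructed planar sets whose mean error over all half-planes is $O((\log N)^2)$. Chen and Travaglini [7] gave the bound $O((\log N)^d)$ for the $d$-dimensional cube, when $N$ is the $d$-th power of an odd integer. Whether these powers of the logarithm are necessary has remained open. The known lower bounds, including the recent ones in [5], concern quadratic means and cannot exclude concentration. To our knowledge, the literature contains no unbounded lower bound for an $L^1$ mean over the directions.

This paper shows that the exponent $d$ is the right one as soon as the offset of the half-space is measured in an $L^q$ norm with $q>1$. Let $U\subset\mathbb R^d$ be a convex body and $P=\{z_1,\dots,z_N\}\subset U$. Put
$$
\sigma=\sum_{i=1}^N\delta_{z_i}-\frac N{|U|}\mathbf 1_U\,dz,\qquad D^{\rm pol}(\theta,t)=\sigma\{z:z\cdot\theta\le t\},
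$$
$$
\Delta_q(P)=\int_{S^{d-1}}\|D^{\rm pol}(\theta,\cdot)\|_{L^q(\mathbb R)}\,d\theta .
$$
Up to normalization, $\Delta_\infty$ is the mean Kolmogorov distance between the projections of $P$ and those of the uniform distribution, while $\Delta_1$ is their sliced Wasserstein distance [6]. For the cube our main result reads
$$
\inf_P\Delta_q(P)\asymp(\log N)^d,\qquad 1<q\le\infty. \tag{1}
$$
At the endpoint we prove
$$
(\log N)^{d-1}\lesssim\inf_P\Delta_1(P)\lesssim(\log N)^d. \tag{2}
$$
We do not close the gap in (2). Both lower bounds hold for all convex polygons, all three-dimensional polytopes and all simple polytopes.

The starting point is an idea of Bartolucci, De Mari, De Vito and Odone [2]. They showed that if hyperplanes are written in affine coordinates, then shearlet coefficients are integrals, over the slope, of one-dimensional wavelet coefficients of the Radon transform. We outline its use for the square. The function $D(v,t)=\sigma\{x+vy\le t\}$ is a primitive in $t$ of the affine Radon transform of $\sigma$, and hence it controls
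$$
F_a(v,t)=\int\psi\Big(\frac{t-x-vy}a\Big)\,d\sigma(x,y).
$$
The argument has three steps.

a) Most parallelograms of width $a$ and area $\varepsilon/N$ contain no point of $P$. A bump on such a parallelogram is a sum of shearlets. It follows, roughly, that $|F_a|$ reaches the height $H=Na$ on a set of measure $1/H$.

b) The same holds for the points in a strip $0\le y\lesssim Y$, with $H=NaY$. Since $y\ge0$ on the square, $F_a$ has a bounded holomorphic extension to $\operatorname{Im}v<0$, and its values at depth $a/Y$ isolate this strip. A single maximal function therefore dominates all scales and all strips.

c) For fixed $H$, the sets arising from different strips hardly overlap. The maximal function then exceeds $H$ on a set of measure $(\log N)/H$, and a sum over dyadic $H$ gives $(\log N)^2$.

Several ingredients have a long history. Empty boxes are the basis of Roth's method [13]. A logarithm produced by a one-sided spectrum is familiar from Littlewood's conjecture on exponential sums, proved in [9, 12]. Our overlap estimate is in the spirit of Journé's lemma [8]. For axis-parallel boxes, lower bounds in spaces close to $L^1$ were obtained by Lacey [10]. The upper bound uses the classical residue method for lattice points in simplices [14].

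What is new is the maximal estimate of Theorem 7, which gives the lower bounds in both (1) and (2), together with a point set that matches it. Section 2 collects the tools, and Section 3 contains the main theorem and its corollaries. The change of coordinates and the upper bound are treated in the appendices.

## 2. Preliminaries

### 2.1. Notation

Throughout, $d\ge2$, $m=d-1$ and $N\ge2$. We write $z=(x,y)\in\mathbb R\times\mathbb R^m$ and $\langle v\rangle=(1+|v|^2)^{1/2}$. Products and quotients of vectors are taken componentwise. The Fourier transform has kernel $e^{-2\pi i\xi\cdot z}$, and for a function of $(v,t)$ it is taken in $t$ only. We put
$$\|u\|_*=\max_{|\alpha|\le d+2}\|\partial^\alpha u\|_\infty .$$
Implicit constants never depend on $N$ or $P$. A dyadic box has *shape* $p\in\mathbb Z^d$ if its sides have lengths $2^{p_1},\dots,2^{p_d}$.

We fix the following real even Schwartz functions on $\mathbb R$.

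- The function $\beta$ equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Thus $\gamma(\tau)=\beta(\tau)-\beta(2\tau)$ is supported in $\frac12\le|\tau|\le2$.
- The function $\varphi$ is strictly positive, $\int\varphi=1$, and $\widehat\varphi$ is supported in $[-1,1]$.
- The wavelet $\psi$ satisfies $\widehat\psi=1$ on the support of $\gamma$, and $\widehat\psi$ is supported in $\Xi=\{\frac14\le|\tau|\le4\}$.

### 2.2. Bodies with a simple edge

**Definition 1.** A convex body *has a simple edge* if, after an invertible affine map, it satisfies
$$
[0,1]^d\subset U\subset\mathbb R\times[0,\infty)^m. \tag{3}
$$

*Example.* Suppose that an edge of a polytope lies in exactly $d-1$ facets. Place the origin at its midpoint, use these facets as the hyperplanes $y_l=0$, and dilate. Then (3) holds. This covers polygons, three-dimensional polytopes and simple polytopes.

An affine map changes $\Delta_q$ only by bounded factors, see Appendix A. In the lower bounds we therefore assume (3).

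### 2.3. The affine Radon transform

Let $\nu$ be a real measure with compact support. Its affine Radon transform at the slope $v\in\mathbb R^m$ is its image under $(x,y)\mapsto x+v\cdot y$. We use the wavelet coefficients
$$
F^\chi_a\nu(v,t)=\int\chi\Big(\frac{t-x-v\cdot y}a\Big)\,d\nu(x,y),\qquad F_a=F_a^\psi .
$$
For a real Schwartz function $u$ on $\mathbb R^d$, define $u_a$ and $G_au$ by
$$
\widehat{u_a}(\xi)=\gamma(a\xi_1)\widehat u(\xi),\qquad \widehat{G_au}(v,\tau)=|a\tau|^m\,\widehat{u_a}(\tau,\tau v).
$$
The next lemma is the form in which we need the coefficient formula and the unitarity used in [2].

**Lemma 2.** *We have*
$$
\int u_a\,d\nu=a^{-d}\iint F_a\nu\;G_au\,dv\,dt,\qquad \|G_au\|_2^2\lesssim a^m\|u_a\|_2^2 .
$$

*Proof.* The Fourier transform of $F_a\nu(v,\cdot)$ is $a\widehat\psi(a\tau)\widehat\nu(\tau,\tau v)$. Both statements follow from Plancherel's theorem in $t$ and the substitution $\xi=(\tau,\tau v)$, whose Jacobian is $|\tau|^m$. ∎

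### 2.4. The maximal discrepancy

Put $D(v,t)=\sigma\{x+v\cdot y\le t\}$, and let $\mathcal A$ be the set of powers of two in $[1/N,1]$. Define
$$
D^\sharp(v,t)=\max_{a\in\mathcal A}\int\frac{|D(v,t-as)|}{(1+|s|)^2}\,ds,\qquad I(P)=\iint\frac{D^\sharp(v,t)}{\langle v\rangle^{d+1}}\,dv\,dt .
$$
Integration by parts gives $F_a^\chi\sigma(v,t)=\int\chi'(s)D(v,t-as)\,ds$. Hence, uniformly for $\chi$ in a bounded set of Schwartz functions,
$$
|F_a^\chi\sigma(v,t)|\lesssim D^\sharp(v,t')\qquad\text{if }a\in\mathcal A,\ |t-t'|\le a. \tag{4}
$$
The following elementary facts are proved in Appendix A.

**Lemma 3.**

(i) *$\Delta_1(P)\lesssim I(P)\lesssim\Delta_1(P)\log N$, and $I(P)\lesssim\Delta_q(P)$ for $1<q\le\infty$.*

(ii) *$|\int u\,d\sigma|\lesssim I(P)\,\|u\|_*$ for every smooth $u$.*

### 2.5. Test functions

We now turn empty parallelepipeds into test functions on the space of hyperplanes.

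**Proposition 4.** *For every $C_0\ge1$ there are $\varepsilon,c\in(0,1)$ with the following property. Let $\nu=\sum\omega_i\delta_{z_i}-\rho\,dz$ be a finite measure with compact support, where $\omega_i\ge0$ and $\rho\ge0$. Let $n>0$ and $0<a\le\delta\le b\le1$, with $\delta=2^Ja$ for an integer $J$, and $nab^m=\varepsilon$. Assume that*
$$
\sum_i\omega_i^{1/2}\le C_0n,\qquad \rho\ge\frac n{C_0}\ \text{ on }[0,1]^d,\qquad \Big|\int u\,d\nu\Big|\le cn\delta^{d+2}\|u\|_*\ \text{ for all smooth }u .
$$
*Let $V\subset[-1,1]^m$ be a box and put $a_s=2^sa$. Then there are functions $g_s(v,t)$, $0\le s<J$, vanishing unless $\operatorname{dist}_\infty(v,V)\le2\delta/b$, such that*

(i) *$|g_s|\lesssim1$ and $\sum_s\|g_s\|_2^2\lesssim|V|/(na)$;*

(ii) *$\iint_Q|g_s|^2\lesssim Ma_s^d$ for every cube $Q$ of side $Ma_s$ with $1\le M\le1/b$;*

(iii) *$\sum_s2^{-s}\iint F_{a_s}\nu\;g_s\gtrsim|V|$.*

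*The implicit constants depend only on $d$ and $C_0$.*

*Proof.* For $w\in V$ consider the even probability density
$$
\Phi(x,y)=\frac1{ab^m}\,\varphi\Big(\frac{x+w\cdot y}a\Big)\prod_{l=1}^m\varphi\Big(\frac{y_l}b\Big).
$$
It gives mass $\gtrsim1$ to the set where $|x+w\cdot y|\le a/8$ and $|y|_\infty\le b/(8d)$, and this set lies in $[-\frac14,\frac14]^d$. Hence $\rho*\Phi\ge2c_1n$ on $[\frac14,\frac34]^d$, with $c_1>0$ depending only on $d$ and $C_0$. On the other hand,
$$
\int\Big(\sum_i\omega_i\Phi(z-z_i)\Big)^{1/2}dz\le C_0n\int\Phi^{1/2}\lesssim n(ab^m)^{1/2}=(\varepsilon n)^{1/2}.
$$
So the atomic part of $\nu*\Phi$ exceeds $c_1n$ only on a set of measure $O(\varepsilon^{1/2})$. Fix $\varepsilon$ so small that
$$E=\{z\in[0,1]^d:\nu*\Phi(z)\le-c_1n\}$$
has measure at least $2^{-d-1}$. The Schwartz function $u=-\mathbf 1_E*\Phi$ then satisfies $\int u\,d\nu\ge2^{-d-1}c_1n$.

Since $\widehat u$ is supported in $|\xi_1|\le1/a$, we have $u=\sum_{s<J}u_{a_s}+u^\flat$, where $\widehat{u^\flat}=\beta(\delta\xi_1)\widehat u$. The function $u^\flat$ arises by smoothing the first factor of $\Phi$ at scale $\delta$. As $\delta\le b$ and $|w|_\infty\le1$, it follows that $\|u^\flat\|_*\lesssim\delta^{-d-2}$. Put $g_s^w=G_{a_s}u$. If $c$ is small enough, Lemma 2 gives
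$$
\sum_sa_s^{-d}\iint F_{a_s}\nu\;g_s^w\gtrsim n,\qquad \sum_sa_s^{-m}\|g_s^w\|_2^2\lesssim\|u\|_2^2\le1. \tag{5}
$$

We can also write $g_s^w(v,t)=-\int_EK_v(t-x-v\cdot y)\,dz$, where
$$
\widehat{K_v}(\tau)=|a_s\tau|^m\gamma(a_s\tau)\,\widehat\varphi(a\tau)\prod_l\widehat\varphi\big(b\tau(v_l-w_l)\big).
$$
This vanishes unless $|v-w|_\infty\le2a_s/b$. In that range the functions $\widehat{K_v}(\cdot/a_s)$ form a bounded subset of $C_c^\infty$, so that
$$|K_v(t)|\lesssim a_s^{-1}(1+|t|/a_s)^{-d-1}.$$
Integrating first in $x$, we get $|g_s^w|\lesssim1$.

Let $Q$ have centre $(v_Q,t_Q)$ and side $Ma_s$. Let $E'$ be the part of $E$ on which $|t_Q-x-v_Q\cdot y|\le dMa_s$. By Lemma 2, its contribution to $g_s^w$ has squared $L^2$ norm $\lesssim a_s^m|E'|\lesssim Ma_s^d$. For $z\in E\setminus E'$ and $(v,t)\in Q$ we have $|t-x-v\cdot y|\ge Ma_s$, so the remaining contribution is $O(M^{-d})$ on $Q$. Thus $g_s^w$ satisfies (ii).

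Finally, set $g_s=(b/a_s)^m\int_Vg_s^w\,dw$. On a cube of side at most $a_s/b$, only a set of $w$ of measure $O((a_s/b)^m)$ contributes. Hence $g_s$ inherits the uniform bound and (ii). The Cauchy–Schwarz inequality and the second part of (5) give $\sum_s\|g_s\|_2^2\lesssim b^m|V|$, which completes (i). Integrating the first part of (5) over $V$ and multiplying by $ab^m$ gives (iii). ∎

### 2.6. The holomorphic extension

For $Y\in(0,1]^m$ put
$$e_Y(y)=\exp\Big(-\sum_ly_l/Y_l\Big),\qquad \sigma_Y=e_Y\sigma .$$
Let $f=\langle v\rangle^{-d-1}D^\sharp$ and define
$$f^*(\cdot,t)=\big(\mathcal M[f(\cdot,t)^{1/2}]\big)^2,$$
where $\mathcal M$ is the strong maximal operator in $v$. Since $\mathcal M$ is bounded on $L^2(\mathbb R^m)$,
$$
\iint f^*\,dv\,dt\lesssim I(P). \tag{6}
$$

**Lemma 5.** *Let $\widehat\chi$ range over a bounded set of smooth functions supported in $\Xi$. Let $a\in\mathcal A$, $r_l=a/Y_l\le1$ and $|v|_\infty\le2$. Then*
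$$
|F_a^\chi\sigma_Y(v,t)|\lesssim f^*(v',t')\qquad\text{whenever }|t-t'|\le a\ \text{ and }\ |v_l-v_l'|\le r_l\ \text{ for all }l .
$$

*Proof.* Since $\sigma$ is real, splitting and conjugation allow us to assume that $\widehat\chi$ is supported in $[\frac14,4]$. Then $\chi$ is entire and bounded on the closed upper half-plane. By (3), we have $y_l\ge0$ on the support of $\sigma$. Therefore
$$
Z_\chi(w)=\int\chi\Big(\frac{t-x-w\cdot y}a\Big)\,d\sigma
$$
is entire on $\mathbb C^m$ and bounded on the set where all $\operatorname{Im}w_l\le0$. By (4), the function $Z_\chi(w)\prod_l(w_l-i)^{-d-1}$ is $O(f(w,t'))$ for real $w$. The square root of its modulus is bounded and subharmonic in each variable, so it is majorized by the iterated Poisson integral of its boundary values.

Fix a circle $\Gamma$ in the open lower half-plane enclosing the points $-i/(2\pi\tau)$, $\frac14\le\tau\le4$. For $\zeta\in\Gamma^m$ the point $w=v+r\zeta$ stays in a bounded set, and its Poisson kernel at $s\in\mathbb R^m$ is $O\big(\prod_lr_l/(r_l^2+(s_l-v_l')^2)\big)$. Consequently
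$$
|Z_\chi(v+r\zeta)|\lesssim f^*(v',t'),\qquad\zeta\in\Gamma^m. \tag{7}
$$
By Cauchy's formula, for $\frac14\le\tau\le4$,
$$
e^{-y_l/Y_l}=\frac1{2\pi i}\oint_\Gamma\frac{e^{-2\pi i\tau r_l\zeta_ly_l/a}}{\zeta_l+i/(2\pi\tau)}\,d\zeta_l .
$$
Inserting this in the Fourier integral of $\chi$, we obtain
$$
F_a^\chi\sigma_Y(v,t)=\frac1{(2\pi i)^m}\oint_{\Gamma^m}Z_{\chi_\zeta}(v+r\zeta)\,d\zeta,\qquad \widehat{\chi_\zeta}(\tau)=\frac{\widehat\chi(\tau)}{\prod_l(\zeta_l+i/(2\pi\tau))}.
$$
The functions $\widehat{\chi_\zeta}$ again form a bounded family, so (7) applies to them uniformly. ∎

### 2.7. An overlap estimate

**Lemma 6.** *Let $\alpha>0$, and let $\Lambda\subset\mathbb Z^d$ be a finite set whose elements are determined by any $d-1$ of their coordinates. For $p\in\Lambda$ let $W_p\ge0$ be constant on dyadic boxes of shape $p$. Assume, for every integer $i\ge0$, that the mean of $W_p$ is at most $2^{-\alpha i}$ on each dyadic box of shape $p'\ge p$ such that $p'_l\ge p_l+i$ for at least two indices $l$.*

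*Given a measurable set $\Omega$, let $\Omega_p$ be the union of the dyadic boxes of shape $p$ contained in it. Then*
$$
\sum_{p\in\Lambda}\int_{\Omega_p}W_p\le C(\alpha,d)\,|\Omega| .
$$

*Proof.* We may assume that $h=\mathbf 1_\Omega\in L^2$. Let $A^l_j$ average the $l$-th variable over dyadic intervals of length $2^j$, and put $T^l_j=A^l_j-A^l_{j+1}$. For fixed $l$ the operators $T^l_j$ are mutually orthogonal projections. The function
$$
h_p=\prod_lA^l_{p_l}h=\sum_{i\in\mathbb N_0^d}\prod_lT^l_{p_l+i_l}h
$$
equals $1$ on $\Omega_p$.

Group the terms according to the first index $k$ at which $i_k$ is maximal, and according to $i'=(i_l)_{l\ne k}$. The sum over $i_k$ telescopes to
$$
h_{p,k,i'}=A^k_{p_k+i^*}\prod_{l\ne k}T^l_{p_l+i_l}h,\qquad i^*\in\{|i'|_\infty,\ |i'|_\infty+1\}.
$$
This function is constant on boxes whose shape is at least $p$ and exceeds $p$ by at least $|i'|_\infty$ in two coordinates. Therefore
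$$
\sum_{p\in\Lambda}\int W_p|h_{p,k,i'}|^2\le2^{-\alpha|i'|_\infty}\sum_{p\in\Lambda}\Big\|\prod_{l\ne k}T^l_{p_l+i_l}h\Big\|_2^2\le2^{-\alpha|i'|_\infty}|\Omega| ,
$$
because $(p_l)_{l\neq k}$ determines $p$. Take square roots and sum over $k$ and $i'$. Minkowski's inequality gives $\sum_p\int W_p|h_p|^2\lesssim|\Omega|$. ∎

## 3. The maximal estimate and its consequences

### 3.1. The main theorem

**Theorem 7.** *Let $U$ satisfy (3). Every set $P$ of $N$ points in $U$ satisfies*
$$I(P)\gtrsim(\log N)^d .$$

*Proof.* For $N$ in a bounded range, apply Lemma 3(ii) to a bump on an empty subcube of $[0,1]^d$. We may thus assume that $N$ is large, and also that $I(P)\le(\log N)^d$.

*Step 1: the parameters.* Put $\kappa=1/(20d)$, and let $\delta$ be the power of two in $(\frac12N^{-4\kappa},N^{-4\kappa}]$. Consider all pairs $(H,k)$ such that
$$
H\in N2^{\mathbb Z}\cap[N^\kappa,N^{2\kappa}],\qquad k\in\mathbb Z^m,\quad0\le k_l\le\kappa\log_2N .
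$$
Their number is $\asymp(\log N)^d$. For such a pair write $|k|=\sum k_l$ and set
$$
Y_l=2^{-k_l},\qquad n=N2^{-|k|},\qquad a=H/n .
$$
Then $a\in\mathcal A$ and $a<\delta$.

Let $\nu$ be the image of $\sigma_Y$ under $(x,y)\mapsto(x,y/Y)$, so that $F_a^\chi\nu(Yv,t)=F_a^\chi\sigma_Y(v,t)$. Extend $e^{-s}$ from $[0,\infty)$ to a Schwartz function and apply Lemma 3(ii). Since $\kappa(6d+13)<1$, we obtain for large $N$
$$
\Big|\int u\,d\nu\Big|\le C(\log N)^dN^{\kappa(d+2)}\|u\|_*\le n\delta^{d+3}\|u\|_* . \tag{8}
$$
The same lemma, applied to $e_Y^{1/2}$, shows that the masses $\omega_i=e_Y(y_i)$ of the atoms of $\nu$ satisfy
$$
\sum_i\omega_i^{1/2}=\frac N{|U|}\int_Ue_Y^{1/2}\,dz+\int e_Y^{1/2}\,d\sigma\lesssim n .
$$
By (3), the density $\rho$ of the negative part of $\nu$ is $\gtrsim n$ on $[0,1]^d$. It is supported in $y\ge0$, where it is $O(ne^{-\sum y_l})$.

Thus Proposition 4 applies with $b=(\varepsilon/H)^{1/m}$ and $V=\prod_l[-Y_l,Y_l]$. Indeed, $\varepsilon N^{-2\kappa}\le b\le N^{-\kappa/m}$, so $\delta\le b$ and $2\delta/b\le\min_lY_l$ for large $N$. We rename $g_s(Yv,t)$ as $g_s(v,t)$, and put $g_s=0$ for $s\ge J$. Then $g_s$ is supported in $|v|_\infty\le2$, and
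$$
\sum_s2^{-s}\iint|F_{a_s}\sigma_Y|\,|g_s|\gtrsim1,\qquad \sum_s\|g_s\|_2^2\lesssim\frac1H . \tag{9}
$$

Call a dyadic box an *$s$-box* if its sides are $a_s/Y_l$ in $v_l$ and $a_s$ in $t$. Let $B$ be a dyadic box that is a union of $s$-boxes and is at least $M$ times longer than they are in two directions, where $M\ge1$ is a power of two. We claim that
$$
\frac1{|B|}\iint_B|g_s|^2\lesssim M^{-\alpha},\qquad\alpha=\frac\kappa{md}. \tag{10}
$$
Let $M'$ be the largest power of two not exceeding $\min(M,1/b)$. Tile $B$ by blocks of $M'\times M'\times1\times\dots\times1$ $s$-boxes. In the rescaled variables each block lies in a cube of side $M'a_s$, so Proposition 4(ii) bounds the mean by $O(1/M')$. This proves (10) when $M\le N^d$, because then $b\le M^{-\alpha}$. When $M>N^d$, use instead $\|g_s\|_2\lesssim1$ and $|B|\ge M^2N^{-d}\ge M$.

*Step 2: large coefficients spread.* Let $s<J$, $i\ge0$ and $|v|_\infty\le2$. We show that
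$$
|F_{a_s}\sigma_Y(v,t)|\lesssim2^{s+i}H+f^*(v',t') \tag{11}
$$
whenever $(v,t)$ and $(v',t')$ lie in the same $(s+i)$-box.

Choose a Schwartz function $\phi$ with spectrum in $[-1,1]$ such that $\phi(t)\ge\sup_{|r|\ge|t|}|\psi(r)|$. A large multiple of the convolution of $\varphi$ with $t\mapsto\sup_{|r|\ge|t|-1}|\psi(r)|$ will do. Put $a'=\min(2^ia_s,\delta)$ and write $\delta=2^La'$. Since $|\nu|\le\nu+2\rho\,dz$, the upper bound on $\rho$ gives
$$
|F_{a_s}\sigma_Y(v,t)|\le F^\phi_{a'}\sigma_Y(v,t)+O(na').
$$
Define $\widehat{\chi_j}(\tau)=\widehat\phi(2^{-j}\tau)\gamma(\tau)$ and $\widehat{\phi_L}(\tau)=\widehat\phi(2^{-L}\tau)\beta(\tau)$. These form bounded families, and
$$
F^\phi_{a'}=\sum_{0\le j<L}2^{-j}F^{\chi_j}_{2^ja'}+2^{-L}F^{\phi_L}_\delta .
$$
The sum is empty unless $a'=2^ia_s$, and in that case Lemma 5 bounds its contribution by $O(f^*(v',t'))$. By (8), the last term contributes $O(2^{-L}n\delta)=O(na')$. Since $na'\le2^{s+i}H$, this proves (11).

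*Step 3: summation.* For $i\in\mathbb Z$ put $i^+=\max(i,0)$. Let $\Omega_{s,i}$ be the union of the $(s+i^+)$-boxes contained in $\{f^*\ge2^{s+i}H\}$. Let $W_{s,i}$ be the function that equals, on each $(s+i^+)$-box, the quadratic mean of $g_s$ over that box.

Let $C$ exceed the constants in (11) and Lemma 5. Suppose that $2C\le|F_{a_s}\sigma_Y|/(2^{s+i}H)<4C$ at a point of the support of $g_s$. Then this point belongs to $\Omega_{s,i}$, by (11) if $i\ge0$ and by Lemma 5 if $i<0$. Hence (9) yields
$$
1\lesssim H\sum_{s\ge0}\sum_{i\in\mathbb Z}2^i\iint_{\Omega_{s,i}}W_{s,i}. \tag{12}
$$
For $i\ge0$, (10) gives $W_{s,i}\lesssim2^{-\alpha i/4}W_{s,i}^{1/2}$. For $i<0$ and $\eta>0$, comparing $W_{s,i}$ with $2^{i/2}/\eta$ gives
$$
2^iW_{s,i}\le\eta\,2^{i/2}W_{s,i}^2+\eta^{-1/2}2^{5i/4}W_{s,i}^{1/2}.
$$
By (9), the terms containing $W_{s,i}^2$ contribute $O(\eta)$ to (12). They are absorbed when $\eta$ is a small constant. For every pair $(H,k)$ we are left with
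$$
1\lesssim\sum_{s,i}2^{-s-\alpha|i|/4}\;2^{s+i}H\iint_{\Omega_{s,i}}W_{s,i}^{1/2}. \tag{13}
$$

Now fix $H,s,i$ and let $k$ vary. Up to a translation independent of $k$, the shape of the $(s+i^+)$-boxes is
$$(|k|+k_1,\ \dots,\ |k|+k_m,\ |k|).$$
Any $d-1$ of these coordinates determine $k$. By (10) and Jensen's inequality, the functions $W_{s,i}^{1/2}$ satisfy the hypothesis of Lemma 6 with exponent $\alpha/4$, up to a constant factor. Summing (13) first over $k$ and then over $H$, we get
$$
(\log N)^d\lesssim\sum_{s,i}2^{-s-\alpha|i|/4}\sum_H2^{s+i}H\,\big|\{f^*\ge2^{s+i}H\}\big|\lesssim\iint f^* .
$$
The last inequality holds because $H$ runs through a geometric progression of ratio two. The theorem now follows from (6). ∎

### 3.2. The optimal order

The matching construction is given in Appendix B.

**Proposition 8.** *For every $N\ge2$ there is a set $P$ of $N$ points in $U=[0,1]^d$ with $\Delta_\infty(P)\lesssim(\log N)^d$.*

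**Corollary 9.** *Let $U\subset\mathbb R^d$ have a simple edge. Every set $P$ of $N$ points in $U$ satisfies*
$$
\Delta_q(P)\gtrsim(\log N)^d\quad(1<q\le\infty),\qquad\Delta_1(P)\gtrsim(\log N)^{d-1}.
$$
*For the cube, (1) and (2) hold.*

*Proof.* The lower bounds follow from Theorem 7 and Lemma 3(i). The functions $D^{\rm pol}(\theta,\cdot)$ are supported in a fixed interval, so $\Delta_q\lesssim\Delta_\infty$ for all $q\ge1$. Proposition 8 then gives the upper bounds. ∎

*Remark.* The proof of Lemma 3 uses $q>1$ only to make the Hardy–Littlewood maximal function locally integrable. Thus (1) remains true with the Orlicz norm of $L\log L$ in place of the $L^q$ norm. For $q=1$ the only loss in our argument is the inequality $I(P)\lesssim\Delta_1(P)\log N$.

## Appendix A. Polar and affine coordinates

Under the map $z\mapsto Az+z_0$, the function $D^{\rm pol}(\theta,t)$ becomes
$$D^{\rm pol}\big(A^T\theta/|A^T\theta|,\ (t-\theta\cdot z_0)/|A^T\theta|\big).$$
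The first argument defines a diffeomorphism of the sphere, so $\Delta_q$ changes by bounded factors.

*Proof of Lemma 3.* (i) For $\theta=(1,v)/\langle v\rangle$ we have
$$
D(v,t)=D^{\rm pol}(\theta,t/\langle v\rangle),\qquad d\theta=\langle v\rangle^{-d}dv .
$$
Moreover $D^{\rm pol}(-\theta,-t)=-D^{\rm pol}(\theta,t)$ almost everywhere. Hence $\Delta_1=2\iint|D|\langle v\rangle^{-d-1}$. The first two inequalities follow by comparing the maximum over $\mathcal A$ with one term and with the sum of all terms.

Let $U$ lie in the ball of radius $R\ge1$ about the origin. The value $D^\sharp(v,t)$ is at most a constant times the Hardy–Littlewood maximal function of $D^{\rm pol}(\theta,\cdot)$ at $t/\langle v\rangle$. For $q>1$, its integral over $|t|\le2R\langle v\rangle$ is therefore $O(\langle v\rangle\|D^{\rm pol}(\theta,\cdot)\|_q)$. For larger $|t|$ we have $D^\sharp(v,t)\lesssim t^{-2}\|D(v,\cdot)\|_1$, whose integral obeys the same bound. Thus $I\lesssim\Delta_q$.

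(ii) Multiply $u$ by a fixed cutoff equal to $1$ on $U$. Then $|\widehat u(\xi)|\lesssim\|u\|_*(1+|\xi|)^{-d-2}$. Also $|\widehat\sigma(\tau\theta)|\le2\pi|\tau|\,\|D^{\rm pol}(\theta,\cdot)\|_1$. Integrating $|\widehat u\,\widehat\sigma|$ in polar coordinates gives $|\int u\,d\sigma|\lesssim\Delta_1\|u\|_*$, and (i) concludes the proof. ∎

## Appendix B. The upper bound

The centres of the cells of a regular grid are not suitable when $d\ge3$. For $N=M^d$ they give $\int(z\cdot\theta)^2d\sigma=-M^{d-2}/12$ for every $\theta$, whence $\Delta_1\gtrsim M^{d-2}$. We therefore correct the grid near the boundary. The proof does not rely on [4] or [7].

*Proof of Proposition 8.* By the Hilbert–Waring theorem, $N$ is a sum of boundedly many $d$-th powers. The measures $\sigma$ add under unions, and moving points by at most $1/N$ to make them distinct changes $\Delta_\infty$ by $O(1)$. So we may assume that $N=M^d$ with $M$ large. Since $\Delta_\infty$ is invariant under dilations, we work in $[0,M]^d$.

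*The nodes.* We first find an integer $K=K(d)$ and points $x_0,\dots,x_{K-1}\in(0,K)$ such that
$$
L(s):=\frac1{2\sinh(s/2)}+\sum_{j<K}\big(e^{-sx_j}-e^{-s(j+1/2)}\big)=\frac1s+O(s^d)\qquad(s\to0). \tag{14}
$$
This requires $\sum_j(x_j^r-(j+\frac12)^r)=c_r$ for $1\le r\le m$, with constants $c_r$ independent of $K$. Take $K$ divisible by $d$. Put $x_j=j+\frac12$, except that $x_{pK/d}=Ku_p$ for $1\le p\le m$. The equations become
$$
\sum_pu_p^r=\sum_p\Big(\frac pd+\frac1{2K}\Big)^r+c_rK^{-r},\qquad1\le r\le m .
$$
The left side has a nonzero Vandermonde Jacobian at $u_p=p/d$. For large $K$, the inverse function theorem gives a solution in $(0,1)^m$.

Let $X$ consist of the points $x_j$ and $M-x_j$ for $j<K$, and of the points $j+\frac12$ for $K\le j<M-K$, counted with multiplicity. Put $P=X^d$. We have $\sum_{x\in X}e^{-sx}=L(s)+e^{-sM}L(-s)$. The same formula with $1/s$ in place of $L(s)$ holds for Lebesgue measure on $[0,M]$. Therefore
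$$
\int e^{-s\,z\cdot\theta}d\sigma=\sum_{\epsilon\in\{\pm1\}^d}e^{-sT_\epsilon}\Psi_\epsilon(s),\qquad \Psi_\epsilon(s)=\prod_{l=1}^dL(\epsilon_l\theta_ls)-\prod_{l=1}^d\frac1{\epsilon_l\theta_ls},
$$
with real numbers $T_\epsilon$. By (14), $\Psi_\epsilon(s)/s$ is holomorphic at $0$.

*Smoothing.* Let $\widetilde D$ be the convolution of $D^{\rm pol}(\theta,\cdot)$ with the centred Gaussian density of variance $2/N^2$. The function $D^{\rm pol}(\theta,\cdot)$ is a nondecreasing function minus one with Lipschitz constant $O(N)$. A nearly extremal value thus persists, up to $O(1)$, on an adjacent interval long enough to carry three quarters of the Gaussian mass. It follows that
$$\|D^{\rm pol}(\theta,\cdot)\|_\infty\lesssim1+\|\widetilde D\|_\infty .$$
Laplace inversion gives
$$
\widetilde D(t)=\sum_\epsilon\frac1{2\pi i}\int_{\operatorname{Re}s=1}e^{s(t-T_\epsilon)}e^{s^2/N^2}\,\frac{\Psi_\epsilon(s)}s\,ds .
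$$

*The residues.* Write $\|r\|_{\mathbb T}$ for the distance from $r$ to $\mathbb Z$. Call $\theta$ *good* if its coordinates are nonzero and $\|h\theta_j/\theta_l\|_{\mathbb T}\ge1/(Nh^2)$ for all $j\ne l$ and all integers $h\ge1$. For good $\theta$, the poles of the integrand are the points $2\pi ih/\theta_l$ with $h\in\mathbb Z\setminus\{0\}$, and they are at most simple.

When $t>T_\epsilon$, move the line of integration to $\operatorname{Re}s=-1$. The Gaussian factor justifies this, using horizontal segments that stay a fixed distance from the poles. When $t\le T_\epsilon$, leave the line in place. On the resulting line we have $|e^{s(t-T_\epsilon)}|\le1$ and $|\Psi_\epsilon|\lesssim\prod_l|\theta_l|^{-1}$. Since $|L(2\pi ir)|\lesssim\|r\|_{\mathbb T}^{-1}$ for real $r$, we obtain
$$
\|\widetilde D\|_\infty\lesssim\frac{\log N}{\prod_l|\theta_l|}+\sum_{l=1}^d\sum_{h\ge1}\frac{e^{-h^2/N^2}}h\,\Pi_{l,h}(\theta),\qquad\Pi_{l,h}(\theta)=\prod_{j\ne l}\|h\theta_j/\theta_l\|_{\mathbb T}^{-1}.
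$$
Choosing $l$ with $|\theta_l|$ maximal shows that $\prod_l|\theta_l|^{-1}\lesssim\sum_l\Pi_{l,1}$.

In the affine coordinates $v_j=\theta_j/\theta_l$, the measure on either hemisphere is $\langle v\rangle^{-d}dv$. Its periodization over $\mathbb Z^m$ has bounded density. Hence the directions that are not good have measure $O(1/N)$, and they contribute $O(1)$ to $\Delta_\infty$. For the same reason, the integral of $\Pi_{l,h}$ over the good directions is $O(\log^m(Nh^2))$. Summing over $h$ gives $\Delta_\infty(P)\lesssim(\log N)^{m+1}$. ∎
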